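\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\CH{\mathbb{C}\mathbb{H}}
\def\e{\varepsilon}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\cY{\mathcal{Y}}
\def\cB{\mathcal{B}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Einstein metrics on hyperbolic hyperplane complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We drill a totally geodesic submanifold $S$ of codimension two out of a closed negatively curved locally symmetric manifold of dimension at least four. We prove that the complement carries a complete Einstein metric of finite volume once the normal injectivity radius of $S$ is large, which can always be arranged in a finite cover (Theorem \ref{thm:main}). This gives noncompact Einstein manifolds of finite volume and negative sectional curvature which are not locally symmetric, in every even dimension at least four. The main case is that of a totally real surface in a complex hyperbolic surface, for which no Einstein model was available. We construct one with three distinct warping functions (Theorem \ref{thm:model}). The construction also gives Einstein metrics with cone angle $2\pi/d$ along such a surface.
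\end{abstract}

\maketitle

\section{Introduction}

By Thurston's hyperbolization theorem, the complement of a simple closed geodesic in a closed hyperbolic $3$-manifold has a complete hyperbolic metric of finite volume. This paper is about the corresponding question in higher dimensions.

Throughout, $(M,g)$ is a closed negatively curved locally symmetric manifold of dimension $n\geq4$, and $S\subset M$ is a closed connected embedded totally geodesic submanifold of codimension two. We take $M$ and $S$ to be orientable, and $M$ to be a complex manifold when it is complex hyperbolic. There are three local models for the pair:
\[
\text{(R)}\ \ (\HH^n,\HH^{n-2}),\qquad \text{(C)}\ \ (\CH^m,\CH^{m-1}),\qquad \text{(T)}\ \ (\CH^2,\HH^2).
\]
In case (T) the surface $S$ is totally real. Belegradek in cases (R) and (C) (\cite{Bel1}, \cite{Bel2}), and Minemyer in case (T) \cite{Min}, constructed complete negatively curved metrics of finite volume on $M\setminus S$. Their warping functions are chosen by hand. Since the end of $M\setminus S$ is not a cusp of a rank one lattice, one cannot ask for a negatively curved locally symmetric metric. The natural substitute for Thurston's metric is an Einstein metric.

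Call a finite cover $M'\to M$ an \emph{$R$-cover} if $S$ lifts to a copy of itself, again written $S$, whose normal injectivity radius in $M'$ is at least $R$. Every pair $(M,S)$ has $R$-covers for all $R$ (Lemma \ref{lem:covers}). A metric is \emph{$A$-regular} if its curvature tensor and each covariant derivative of that tensor are bounded.

\begin{theorem}\label{thm:main}
For every pair $(M,S)$ there is $R_0$ such that, for every $R_0$-cover $M'$, the manifold $M'\setminus S$ admits a complete $A$-regular metric $\hat g$ of finite volume with $\Ric(\hat g)=-\hat g$. Moreover:
\begin{enumerate}
\item In case {\rm(R)} with $n=4$, and in case {\rm(C)}, the sectional curvature of $\hat g$ is negative.
\item In case {\rm(T)}, the curvature operator of $\hat g$ is negative definite on anti-self-dual $2$-forms. The sectional curvature is negative outside a compact shell around the cusp whose size does not depend on $M'$.
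\end{enumerate}
\end{theorem}

The metric $\hat g$ is close to $g$ far from $S$, while its cusp is locally asymptotic to $\HH^2\times S$. So it is not locally symmetric. Arithmetic lattices of the simplest type provide pairs $(M,S)$ of each kind, and we obtain the following.

\begin{cor}\label{cor:main}
In every even dimension $n\geq4$ there are complete noncompact Einstein manifolds of finite volume and negative sectional curvature which are not locally symmetric. For $n=4$ they can be chosen with holonomy $SO(4)$.
\end{cor}

The last claim holds in case (R), because the curvature operator is invertible wherever $\hat g$ is close to $g$. These appear to be the first such examples. The construction in case (T) also applies to positive cone angles.

\begin{theorem}\label{thm:orbifold}
Let $(M,S)$ be as in case {\rm(T)} and let $d\geq2$ be an integer. If $R$ is large and $M'$ is an $R$-cover, then the orbifold $M'$ with cone angle $2\pi/d$ along $S$ admits an Einstein metric whose curvature operator is negative definite on anti-self-dual $2$-forms. Hence so does every cover of $M'$ branched to order $d$ along the whole preimage of $S$.
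\end{theorem}

\begin{remark}[Earlier work]
Einstein metrics with cone angle $2\pi/d$ were found in case (R) by Fine and Premoselli \cite{FP} for $n=4$ and by Hamenst\"adt and J\"ackel \cite{HJ} for all $n$. Case (C) was treated by Guenancia and Hamenst\"adt \cite{GH}, and their model was made explicit by Lafont and Minemyer \cite{LM}. Theorem \ref{thm:orbifold} supplies an Einstein metric for the remaining pair. We follow these papers in gluing a model into $M'$ and perturbing. The use of subgroup separability, and of $L^2$ and H\"older norms together, comes from \cite{HJ}.

In case (C) our metric is K\"ahler, and its existence is a theorem of R.~Kobayashi \cite{Kob} which needs no hypothesis on $R$. Only the sign of the curvature is new there. Li and Liu \cite{LL} have constructed circle invariant Einstein $4$-manifolds of infinite volume with cusps like ours. Einstein metrics with three distinct warping functions have been studied for the group $SU(2)$, for instance in the self-dual case \cite{Hit}, in the K\"ahler case \cite{DS}, and with computer assistance \cite{Wang}.
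\end{remark}

\begin{remark}[What is not proved]
We need $M$ to be closed and the tube around $S$ to be wide, whereas \cite{Bel1}, \cite{Bel2} and \cite{Min} need neither. We do not determine the sign of the sectional curvature on the compact shell in case (T). In case (R) with $n\geq5$ we do not determine it deep in the cusp, where the correction to the model may decay more slowly than the smallest curvatures.
\end{remark}

The proof is organized as follows. In cases (R) and (C), rotation about $S$ is a local isometry and the Einstein models are explicit. In case (T) there is no such circle of isometries, and the three warping functions must all differ. In Section \ref{sec:equations} we write the Einstein condition for them as a polynomial system. In Section \ref{sec:local} we construct a two-parameter family of solutions which come out of a cusp or a cone point. In Sections \ref{sec:shooting} and \ref{sec:infinity} we show that one member of the family is asymptotic to $\CH^2$.

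The gluing occupies Sections \ref{sec:models} through \ref{sec:proof}. It has two features which are absent in the closed case. The curvature terms that make the linearized operator positive tend to zero in the cusp. Also, when $n=4$ the hyperbolic structure on $S$ at the end of the cusp has to be treated as an unknown.

\begin{remark}[Conventions]
We scale $g$ so that $\Ric(g)=-g$. We write $g_S$ for the multiple of the metric of $S$ with $\Ric(g_S)=-g_S$, and $P\to S$ for the unit normal bundle. The curvature operator $\cR$ of the unit sphere is the identity. In dimension four, $\cR^\pm$ are its diagonal blocks on $\Lambda^\pm$. The action $\mathring\cR$ on symmetric $2$-tensors sends the metric to its Ricci tensor.
\end{remark}

\section{The Einstein equations about a totally real plane}\label{sec:equations}

In Sections \ref{sec:equations} through \ref{sec:infinity} we are in case (T), so $P=\pi_1(S)\backslash PSL_2(\R)$. Let $\sigma_1,\sigma_2,\sigma_3$ be left invariant forms with
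\[
d\sigma_1=-\sigma_2\wedge\sigma_3,\qquad d\sigma_2=\sigma_3\wedge\sigma_1,\qquad d\sigma_3=\sigma_1\wedge\sigma_2 .
\]
Then $\sigma_1$ is a connection form of period $2\pi$, and $\sigma_2^2+\sigma_3^2=g_S$. We consider metrics
\begin{equation}\label{eq:lambda}
\lambda=dr^2+a(r)^2\sigma_1^2+b(r)^2\sigma_2^2+c(r)^2\sigma_3^2 .
\end{equation}
By \cite[Sections 2 and 5]{Min}, after rescaling, the metric $g$ has this form around $S$, with
\begin{equation}\label{eq:CH}
a=\ell\sinh(r/\ell),\qquad b=\ell\cosh(r/\ell),\qquad c=\ell\cosh(2r/\ell),\qquad \ell=\sqrt6 .
\end{equation}
For a general $\lambda$ put
\begin{gather*}
p=\frac{a^2+b^2+c^2}{2bc}-a',\qquad q=b'+\frac{a^2+b^2-c^2}{2ac},\qquad w=c'+\frac{a^2-b^2+c^2}{2ab},\\
B_1=2a'+p,\qquad B_2=2b'-q,\qquad B_3=2c'-w,
\end{gather*}
and
\begin{align*}
x_1&=\frac{qw+p}{bc},& x_2&=\frac{q-pw}{ac},& x_3&=\frac{w-pq}{ab},\\
y_1&=\frac{B_2B_3+B_1}{bc},& y_2&=\frac{B_1B_3-B_2}{ac},& y_3&=\frac{B_1B_2-B_3}{ab}.
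\end{align*}
We also write $(a_1,a_2,a_3)=(a,b,c)$, and $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$.

\begin{lemma}\label{lem:einstein}
The metric $\lambda$ is Einstein if and only if
\begin{equation}\label{eq:einstein}
p'=-ax_1,\qquad q'=bx_2,\qquad w'=cx_3 .
\end{equation}
In that case $B_i'=a_iy_i$, the eigenvalues of $\cR^+$ and $\cR^-$ are $-x_i$ and $-y_i$, the Einstein constant is $-(x_1+x_2+x_3)$, and
\begin{equation}\label{eq:bianchi}
y_i'=\frac{B_j}{a_j}(y_k-y_i)+\frac{B_k}{a_k}(y_j-y_i).
\end{equation}
\end{lemma}

\begin{proof}
Let $e^0=dr$, $e^i=a_i\sigma_i$ and $\omega_i^\pm=e^0\wedge e^i\pm e^j\wedge e^k$. The Koszul formula gives $\nabla\omega_i^\pm=\theta_k^\pm\otimes\omega_j^\pm-\theta_j^\pm\otimes\omega_k^\pm$, where
\[
(\theta_1^+,\theta_2^+,\theta_3^+)=(-p\sigma_1,\,q\sigma_2,\,w\sigma_3),\qquad \theta_i^-=-B_i\sigma_i .
\]
The curvature forms of $\Lambda^\pm$ are $d\theta_i^\pm+\theta_j^\pm\wedge\theta_k^\pm$. For example, the first one for $\Lambda^+$ is $-(p'/a)\,e^0\wedge e^1+x_1\,e^2\wedge e^3$. A $4$-dimensional metric is Einstein exactly when the curvature of $\Lambda^+$ is self-dual, and also exactly when that of $\Lambda^-$ is anti-self-dual \cite[Chapter 13]{Bes}. This gives everything except \eqref{eq:bianchi}. That formula follows by differentiating $a_ja_ky_i$ and using $B_i'=a_iy_i$.
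\end{proof}

For the metric \eqref{eq:CH} we find $p=q=0$, $w=3\sinh(2r/\ell)$, $x=(0,0,1)$ and $y=(\frac13,\frac13,\frac13)$. In particular our orientation is the complex one.

We now remove the scale. Put $\tau=a/b$ and $\gamma=c/b$, define $s$ by $ds=\frac{b}{ac}\,dr$, and write a dot for $d/ds$. With
\[
\Theta=1+\tau^2-\gamma(p+\tau q),
\]
the equations \eqref{eq:einstein} and the definitions of $p,q,w$ become
\begin{equation}\label{eq:system}
\begin{gathered}
\dot\tau=\tau\Theta,\qquad \dot\gamma=\gamma(\tau w-\gamma\tau q+1-\gamma^2),\\
\dot p=-\tau^2(qw+p),\qquad \dot q=q-pw,\qquad \dot w=\gamma^2(w-pq),
\end{gathered}
\end{equation}
together with $\dot b/b=\gamma\tau q+\frac12(\gamma^2-1-\tau^2)$. Thus a solution of \eqref{eq:system} with $\tau,\gamma>0$ determines an Einstein metric up to scale. In these variables
\begin{equation}\label{eq:B}
\begin{gathered}
\gamma B_1=1+\tau^2+\gamma^2-\gamma p,\qquad \gamma\tau B_2=\gamma\tau q+\gamma^2-1-\tau^2,\\
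\tau B_3=\tau w+1-\tau^2-\gamma^2,
\end{gathered}
\end{equation}
and
\begin{equation}\label{eq:Bdot}
\dot B_2=B_1B_3-B_2,\qquad \dot B_3=\gamma^2(B_1B_2-B_3).
\end{equation}

The next three sections prove the following.

\begin{theorem}\label{thm:model}
Let $\beta=0$, or $\beta=1/d$ with $d\geq2$ an integer. There is a metric $\lambda$ of the form \eqref{eq:lambda} with $\Ric(\lambda)=-\lambda$ and the following properties.
\begin{enumerate}
\item If $\beta=0$, the inner end is a complete cusp of finite volume. If $\beta=1/d$, it closes up to a smooth orbifold with cone angle $2\pi/d$ along a copy of $S$.
\item The operator $\cR^-$ is negative definite everywhere.
\item At the outer end $w\to\infty$. Use $w$ as the radial coordinate for both $\lambda$ and the metric $g$ of \eqref{eq:CH}. Then $|\nabla^j(\lambda-g)|_g=O(w^{-3/2})$ for all $j\geq0$.
\end{enumerate}
\end{theorem}

\section{Solutions near a cusp or a cone point}\label{sec:local}

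\subsection{The case $b=c$}
The circle invariant solutions are the classical Taub--NUT metrics over a hyperbolic base. We need them in the following form. For $\mu\geq1$ and small $\rho>0$ put
\[
f_1=1+\mu\rho,\qquad f_2=1+(\mu-1)\rho,\qquad \Lambda=1-\beta+2\mu\beta,\qquad C_0=1-\beta-\tfrac13\Lambda,
\]
and define
\begin{equation}\label{eq:biaxial}
\begin{gathered}
x_1=\tfrac13\Lambda+C_0f_1^{-3},\qquad p=1-\beta-\int_0^\rho x_1\,d\rho,\qquad b=c=\sqrt{f_1f_2},\\
q=w=\sqrt{b^2x_1-p},\qquad a=\frac{qb}{\mu f_2},\qquad dr=\frac{d\rho}a .
\end{gathered}
\end{equation}
Then $x_2=x_3=\mu(1-p)/f_1=\frac13\Lambda-\frac12C_0f_1^{-3}$. Using $\mu f_2-(\mu-1)f_1=1$, one finds
\[
(q^2)_\rho=2\mu f_2x_2,\qquad b'=q-\tfrac12\tau,\qquad a'=1+\tfrac12\tau^2-p .
\]
So \eqref{eq:biaxial} is Einstein with constant $-\Lambda$. Furthermore
\begin{equation}\label{eq:biaxialB}
B_2=B_3=(\mu-1)f_1\tau,\qquad y_2=y_3=(\mu-1)(1+\tau^2-p)/f_2 .
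\end{equation}

If $\beta=1/d$, then $a^2=2\beta\rho+O(\rho^2)$ is a smooth function of $\rho$. The metric therefore closes up at $\rho=0$ as an orbifold with cone angle $2\pi\beta$. As $s\to-\infty$ we have $\tau\asymp e^{\beta s}$ and $\Theta\to\beta$.

If $\beta=0$, then
\[
a^2=\tfrac13\rho^2\,(1+f_1^{-1}+f_2^{-1}),
\]
and $\rho\to0$ is a cusp. There $\tau$, $\Theta$ and $1-p$ all equal $\rho+O(\rho^2)$, and $\rho\sim1/|s|$.

\subsection{Breaking the circle symmetry}
Write $X=(\tau,p,q,w,\gamma)$ and restrict $\mu$ to $[1,100]$. Let $X_{\mu,0}$ be the solution of \eqref{eq:system} given by \eqref{eq:biaxial}, with $s=0$ at $\rho=\rho_0$.

\begin{lemma}\label{lem:family}
There are $\xi_0,\rho_0>0$ and solutions $X_{\mu,\xi}$ of \eqref{eq:system} on $(-\infty,0]$, depending continuously on $(\mu,\xi)\in[1,100]\times[0,\xi_0]$, such that:
\begin{enumerate}
\item $|X_{\mu,\xi}-X_{\mu,0}|\leq C\xi e^{5s/4}$, and $w-q=\xi$ at $s=0$.
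\item $p>0$ and $0<\tau<1$ for $s\leq0$.
\item If $\xi=\xi_0$ then $q(0)<0$.
\item If $\xi>0$ then $\gamma>1$ and $w>\gamma q$ for $s\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $s\to-\infty$, $X_{\mu,0}$ tends to the rest point $(0,1-\beta,0,0,1)$. The linearization there has eigenvalues $\beta,0,\beta,-2$ and $2-\beta$. Only the last one exceeds $5/4$, and its eigenvector is $v=(0,0,-\frac12,\frac12,0)$.

If $\rho_0$ is small, a small difference $X-X_{\mu,0}$ satisfies this linear system up to a term which vanishes at $0$ and has small Lipschitz constant, uniformly for $s\leq0$. Integrate the $v$-component from $0$, with initial value $\xi v$, and the other components from $-\infty$. The resulting integral equation is a contraction in the norm $\sup e^{-5s/4}|\cdot|$. This gives the family, (1) and (2), with $\xi_0$ independent of small $\rho_0$. We may also assume that $X_{\mu,\xi}(0)-X_{\mu,0}(0)$ is within $\xi/4$ of $\xi v$. Then (3) holds after decreasing $\rho_0$.

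For (4), put $U=w-\gamma q$ and $Z=\gamma-1$. By \eqref{eq:system},
\begin{equation}\label{eq:UZ}
\dot U=(\gamma^2+\gamma p-\gamma\tau q)U+2\gamma(\gamma+1)qZ,\qquad \dot Z=\gamma\tau U-\gamma(\gamma+1)Z .
\end{equation}
For $s\leq0$ the matrix of this system is close to $\mathrm{diag}(2-\beta,-2)$. A solution with $|Z|>|U|$ at some time would be unbounded as $s\to-\infty$, so $|Z|\leq|U|$. Since $U+qZ=\xi>0$ at $s=0$, we have $U(0)>0$, and $U$ cannot vanish. Integrating the second equation from $-\infty$ gives $Z>0$.
\end{proof}

Until the end of Section \ref{sec:shooting} we scale each metric so that $b\to1$ as $s\to-\infty$.

\section{Choosing the two parameters}\label{sec:shooting}

Continue $X_{\mu,\xi}$ forward, and let $I=(-\infty,s_*)$ be the maximal interval on which
\[
p>0,\qquad q>0,\qquad \tau<2 .
\]
By Lemma \ref{lem:family}(1), all these intervals contain a common half-line. Put $\tau_*=\sup_I\tau$. In $\CH^2$ we have $w\to\infty$ and $\tau\to1$. We look for a member of the family with the same behavior.

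\begin{lemma}\label{lem:invariants}
The following hold on $I$.
\begin{enumerate}
\item $\gamma\geq1$, $w\geq\gamma q$ and $\Theta>0$. Also $p<1$ decreases, and $\tau$ and $w$ increase.
\item If $\mu=1$ then $B_2=B_3=0$.
\item If $\mu>1$ then all $B_i$ and $y_i$ are positive, and $B_2B_3\geq(\mu-1)^2a^2$.
\item $\gamma^2\leq1+\tau w$. As long as $\tau\leq1$, we also have $\tau w\leq3\gamma^2$.
\item If $p<\frac12$ and $\tau+12/w<1$ at some time, then $\tau_*<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The off-diagonal entries in \eqref{eq:UZ} are positive on $I$, so $U$ and $Z$ stay nonnegative. From \eqref{eq:system} we compute
\[
\dot\Theta=2\tau(\tau-\gamma q)\Theta+\gamma(p+\tau q)(\tau^2+\gamma^2-1).
\]
The last term is positive, and $\Theta>0$ near $-\infty$. So $\Theta>0$ on $I$. The remaining claims follow from \eqref{eq:system}.

(2) For $\mu=1$ we have $(B_2,B_3)=O(e^{5s/4}/\tau)$, by \eqref{eq:B}, \eqref{eq:biaxialB} and Lemma \ref{lem:family}(1). This is $O(e^{3s/4})$. As $s\to-\infty$ the matrix of \eqref{eq:Bdot} converges to one with eigenvalues $\beta\leq\frac12$ and $-2-\beta$. Only the zero solution decays that fast.

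(3) By \eqref{eq:B}, $B_1\geq2-p>1$. By \eqref{eq:biaxialB} and Lemma \ref{lem:family}(1), the $B_i$ and $y_i$ are positive near $-\infty$, and $B_2B_3/a^2\to(\mu-1)^2$ there. The system \eqref{eq:Bdot} keeps $B_2$ and $B_3$ positive. Then \eqref{eq:bianchi} shows that $\min_iy_i$ is nondecreasing. Finally, \eqref{eq:Bdot} and the arithmetic--geometric mean inequality give
\[
\frac{d}{ds}\log(B_2B_3)\geq2\gamma B_1-1-\gamma^2=2\frac{\dot a}a+\tau^2 .
\]

(4) The first inequality follows from $B_3\geq0$. Since $\Theta>0$, we have $\Theta+2\gamma\tau q\leq2(1+\tau^2)$. So for $\tau\leq1$,
\begin{equation}\label{eq:ratio}
\frac d{ds}\log\frac{\tau w}{\gamma^2}=\Theta+2\gamma\tau q-2+\gamma^2\Big(3-\frac{pq}w\Big)-2\tau w\leq5\gamma^2-2\tau w .
\end{equation}
The ratio $\tau w/\gamma^2$ starts at $0$, and so it cannot reach $3$.

(5) While $\tau\leq1$ and $p<\frac12$, we have $\Theta\leq2$ and $w-pq\geq w/2$. Hence, by (4),
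\[
\frac{d\tau}{dw}=\frac{\tau\Theta}{\gamma^2(w-pq)}\leq\frac{4\tau}{\gamma^2w}\leq\frac{12}{w^2}.
\]
Thus $\tau+12/w$ is nonincreasing.
\end{proof}

\begin{proposition}\label{prop:shooting}
There are $\mu>1$ and $\xi>0$ for which $w\to\infty$ and $\tau\to1$ as $s\to s_*$.
\end{proposition}

\begin{proof}
Suppose that $w$ is bounded on $I$. Then all five variables are bounded, by Lemma \ref{lem:invariants}. Also $s_*<\infty$, because $\dot w\geq(1-p)w$. So the solution extends past $s_*$, and at $s_*$ one of $p=0$, $q=0$, $\tau=2$ holds.

Let $\mathcal P$ be the set of parameters for which $w$ is bounded, $\tau_*<2$ and $p(s_*)=0$. Define $\mathcal Q$ in the same way, with $q(s_*)=0$. The pair $(p,q)$ solves a homogeneous linear system, so $\mathcal P$ and $\mathcal Q$ are disjoint. Both are open, since at the exit time we have $\dot p=-\tau^2qw<0$ or $\dot q=-pw<0$. For parameters outside $\mathcal P\cup\mathcal Q$, the previous paragraph and Lemma \ref{lem:invariants}(4) give
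\begin{equation}\label{eq:escape}
\tau_*\leq1\quad\Longrightarrow\quad w\to\infty,\quad\gamma\to\infty,\quad p<2/\gamma\to0 .
\end{equation}
We examine the four sides of the rectangle $[1,100]\times[0,\xi_0]$.

\smallskip\noindent\emph{The side $\xi=\xi_0$.} It lies in $\mathcal Q$, by Lemma \ref{lem:family}(2) and (3).

\smallskip\noindent\emph{The side $\xi=0$.} Here $\gamma=1$ and $w=q\geq\tau$. So $\dot\tau\leq\tau(1-p)$ and $\dot p\leq-\tau^4$, which shows that $\tau^4-2(1-p)^2$ is nonincreasing. Thus $\tau^4\leq2$. Since $\tau w<1+\tau^2$, the increasing function $w=q$ is bounded. So this side lies in $\mathcal P$.

\smallskip
The closed set of parameters outside $\mathcal P\cup\mathcal Q$ separates these two sides. It therefore contains a connected set $\Gamma$ which meets the other two.

\smallskip\noindent\emph{The side $\mu=1$.} Here $B_2=0$ and $q>0$, so \eqref{eq:B} gives $\gamma^2<1+\tau^2$. By \eqref{eq:escape}, every point of $\Gamma$ on this side has $\tau_*>1$.

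\smallskip\noindent\emph{The side $\mu=100$.} As long as $\tau\leq1$ and $\gamma\leq4$, we have $a'\leq(2+\gamma^2)/2\gamma\leq\frac94$. Since $(bc)'=cB_2+bB_3+a$, Lemma \ref{lem:invariants}(3) gives
\[
(\sqrt{bc}\,)'\geq\sqrt{B_2B_3}\geq99a\geq44aa' .
\]
Hence $\sqrt{bc}\geq1+22a^2\geq9a$, and $\tau=\sqrt\gamma\,a/\sqrt{bc}\leq\frac29$. If $\gamma$ never reaches $4$, then $\tau_*\leq\frac29$. Otherwise, when it first does, we have $p<\frac12$ and $w\geq15/\tau>60$, and Lemma \ref{lem:invariants}(5) applies. In both cases $\tau_*<1$.

\smallskip
The condition $\tau_*>1$ is open. The condition $\tau_*<1$ is open in $\Gamma$, because by \eqref{eq:escape} it implies the open hypothesis of Lemma \ref{lem:invariants}(5). Both conditions hold somewhere on the connected set $\Gamma$. So some point of $\Gamma$ has $\tau_*=1$. At that point $\mu>1$ and $\xi>0$, and $w\to\infty$ by \eqref{eq:escape}.
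\end{proof}

\section{Convergence to the complex hyperbolic metric}\label{sec:infinity}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $\lambda$ be the metric given by Proposition \ref{prop:shooting}, and let $\lambda^\circ$ be the metric \eqref{eq:biaxial} with the same $\mu$. Their Einstein constants agree, since $\Lambda=x_1+x_2+x_3$ can be computed in the limit $s\to-\infty$. Multiply both by $\Lambda$, so that $\Ric(\lambda)=-\lambda$.

\smallskip\noindent\emph{The inner end.}
Compare the two metrics in the coordinate $s$, in which
\[
\lambda=b^2(\tau^2\gamma^2ds^2+\tau^2\sigma_1^2+\sigma_2^2+\gamma^2\sigma_3^2).
\]
By Lemma \ref{lem:family}(1) and \eqref{eq:system}, the relative differences of the coefficients and their $s$-derivatives are $O(e^{5s/4}/\tau)$.

If $\beta=0$, then $s\sim-1/\rho$. So $\lambda-\lambda^\circ$ and its covariant derivatives are $O(\rho^j)$ for every $j$, and the end is a cusp.

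If $\beta=1/d$, let $r$ be the $\lambda^\circ$-distance to the core, so that $e^s\asymp r^d$. Then $\nabla^j(\lambda-\lambda^\circ)=O(r^{3/2-j})$, and $\lambda$ is of class $C^{1,1/2}$ in orbifold charts. It is Einstein off a submanifold of codimension two, hence Einstein in the sense of distributions. By elliptic regularity it is smooth in harmonic coordinates. This proves (1).

Part (2) follows from Lemma \ref{lem:invariants}(3). At the core it follows from \eqref{eq:biaxialB}, since $\mu>1$ and $\beta>0$.

\smallskip\noindent\emph{The outer end.}
By Lemma \ref{lem:invariants}, we have $\gamma^2\asymp w$, and $\Theta$, $\gamma p$ and $\gamma q$ are bounded. Put $D=w\,d/dw$ and $\zeta=\gamma^2/w$. The identity in \eqref{eq:ratio} reads $D\log(\tau/\zeta)=3-2\tau/\zeta+o(1)$. Therefore $\zeta\to\frac23$.

Because $p$ and $q$ are both positive, \eqref{eq:system} now gives $D\log(p+q)\to-\frac32$. In particular $p,q=O(w^{-1})$. Substituting this in \eqref{eq:system}, we obtain
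\begin{equation}\label{eq:outer}
D\tau=\frac{\tau(1+\tau^2)}{\zeta w}+O(w^{-3/2}),\qquad D\zeta=2\tau+\frac2w-3\zeta+O(w^{-3/2}).
\end{equation}
The functions $\tau_g,\zeta_g$ of the metric \eqref{eq:CH} solve these equations without error terms, and they have the same limits. Integrating the first equation from infinity gives $\tau-\tau_g=O(w^{-1})$. The second then gives $\zeta-\zeta_g=O(w^{-1})$. Repeating the two steps improves both estimates to $O(w^{-3/2})$.

The relation $x_1+x_2+x_3=1$ and the equation for $w'$ recover the metric:
\[
b^2=\frac{qw+p}\gamma+\frac{q-pw}{\tau\gamma}+\frac{w-pq}\tau=\frac w\tau\big(1+O(w^{-3/2})\big),\qquad dr=\frac{\tau b\,dw}{\gamma(w-pq)} .
\]
So $|\lambda-g|_g=O(w^{-3/2})$. The $D$-derivatives of $p$ and $q$ are linear in $(p,q)$ with bounded coefficients. Hence these estimates may be differentiated any number of times, and (3) follows.
\end{proof}

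\section{The three models and the approximate metric}\label{sec:models}

\subsection{Case (R)}
Scale $g$ temporarily to have curvature $-1$. Let $\sigma$ be the flat connection form of $P$, and consider the Einstein metrics of \cite[Section 3]{FP}:
\[
\frac{du^2}V+V\sigma^2+u^2\,g|_S,\qquad V=u^2-1+\nu u^{3-n}.
\]
For $\nu=0$ this is $g$. Let $\lambda$ be the metric with $\nu=\frac2{n-1}u_0^{n-3}$, where $u_0^2=\frac{n-3}{n-1}$. Then $V$ is convex and has a double zero at $u_0$, which gives a cusp. The curvature operator is diagonal, with entries $-V''/2$, $-V'/2u$ and $-(1+V)/u^2$. These are negative for $u>u_0$. As $u\to\infty$ we have $\lambda-g=O(u^{1-n})$, while a shell of unit width has volume $O(u^{n-1})$.

\subsection{Case (C)}
Let $\sigma$ be the multiple of the connection form for which $d\sigma$ is the K\"ahler form of $g_S$. The Calabi ansatz gives the K\"ahler--Einstein metrics of \cite{LM}:
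\[
\frac{df^2}V+V\sigma^2+fg_S,\qquad V=\frac{2f^2}{m+1}-\frac{2f}m+\nu f^{1-m}.
\]
Again $\nu=0$ is $g$. Let $\lambda$ be the metric with $\nu=\frac2{m(m+1)}$, for which $V$ has a double zero at $f=1$.

The vertical and horizontal holomorphic sectional curvatures are $-V''/2$ and $-\frac2{mf}-V/f^2$, and the mixed bisectional curvature is $-\frac12(V/f)'$. It follows that the curvature tensor is a sum of three tensors of constant negative holomorphic curvature. One is vertical and one is horizontal. The third is defined on the whole tangent space, and its holomorphic curvature is $-\frac2{m+1}(1-f^{-m-1})$. Thus the sectional curvature is at most $-\frac1{2(m+1)}(1-f^{-m-1})$.

Identify $\lambda$ with $g$ at equal values of $\int_f^\infty df/V$. This identification is holomorphic. Under it $\lambda-g=O(f^{-m-1})$, while a shell of unit width has volume $O(f^m)$.

\subsection{Common properties}
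In case (T), let $\lambda$ be the metric of Theorem \ref{thm:model} with $\beta=0$. There a shell of unit width has volume $O(w^2)$. So in all three cases we have a complete metric $\lambda$ on $\R\times P$, scaled to $\Ric(\lambda)=-\lambda$, with the following properties. The estimates in (M1) and (M2) hold with all derivatives.

\begin{itemize}
\item[(M1)] The inner end is a cusp $\{t\geq0\}$ on which $\lambda=\lambda^\circ+O(e^{-2t})$, where
\[
\lambda^\circ=dt^2+a^2\sigma^2+b^2g_S,\qquad e^ta=1+O(e^{-t}),\qquad b=1+O(e^{-t}).
\]
Here $\lambda^\circ$ is Einstein and $\sigma$ is a multiple of the connection form of $P$. In cases (R) and (C), $\lambda=\lambda^\circ$.
\item[(M2)] On the shell $\{R-2\leq r\leq R-1\}$, where $r$ is the $g$-distance to $S$, the tensor $\lambda-g$ tends to $0$ uniformly and in $L^2$ as $R\to\infty$.
\item[(M3)] Let $-\kappa$ be the largest sectional curvature at a point in cases (R) and (C), and the largest eigenvalue of $\cR^-$ in case (T). Then $\kappa>0$ everywhere. For some $c_0>0$ and all large $t$, the sectional curvatures of $\lambda^\circ$ are at most $-c_0e^{-t}$. In case (T), so are all the eigenvalues of its curvature operator.
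\end{itemize}
The last statement holds because $x_1,y_1\to1$, $x_2=x_3\sim\mu\rho$ and $y_2=y_3\sim(\mu-1)\rho$, with $\mu>1$ and $\rho\sim e^{-t}$.

\begin{lemma}\label{lem:covers}
The pair $(M,S)$ has an $R$-cover for every $R$.
\end{lemma}

\begin{proof}
The group $H=\pi_1(S)$ is the stabilizer in $\pi_1(M)$ of a lift $\tilde S$, so it is the intersection of $\pi_1(M)$ with an algebraic subgroup. Such a subgroup of a finitely generated linear group is an intersection of subgroups of finite index \cite[Lemme principal]{Ber}. Since $S$ is compact, only finitely many double cosets $H\varphi H\neq H$ satisfy $\mathrm{dist}(\tilde S,\varphi\tilde S)\leq2R$. Take a subgroup of finite index which contains $H$ and omits a representative of each.
\end{proof}

Let $M'$ be an $R$-cover and put $N=M'\setminus S$. Define a metric $g_R$ on $N$ to be $\lambda$ inside the shell of (M2) and $g$ outside it. On the shell we interpolate with a fixed cutoff function. In case (C) we interpolate instead between the logarithms of the two volume forms. This gives a volume form $\Omega$, and we let $g_R$ have K\"ahler form $\omega_R=i\partial\bar\partial\log\Omega$.

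From now on, constants are independent of $R$ and $M'$, and $o(1)$ refers to $R\to\infty$. The metrics $g_R$ are uniformly $A$-regular. Outside the cusp their unit balls have volume bounded below, because $M'$ covers $M$. For each $t_1$, the function $\kappa$ of $g_R$ has a uniform positive lower bound off $\{t>t_1\}$.

\section{The linearized operator}\label{sec:linear}

In cases (R) and (T), let $L=\nabla^*\nabla-2\mathring\cR$ act on the symmetric $2$-tensors of $(N,g_R)$. In case (C), let $L=\nabla^*\nabla+2$ act on functions. Fix $\alpha\in(0,1)$. We write $|h|_{j,\alpha}(x)$ for the $C^{j,\alpha}$ norm of the pullback of $h$, by the exponential map, to a ball of small fixed radius in $T_xN$.

\subsection{The operator in the cusp}
By (M1), the cusp is within $O(e^{-t})$ of the metric $dt^2+e^{-2t}\sigma^2+g_S$. That metric is a Riemannian submersion over $S$. Its fibers are totally geodesic hyperbolic cusps, and its O'Neill tensor is $O(e^{-t})$. Write $\mathcal V\oplus\mathcal H$ for the vertical and horizontal splitting. Up to an operator of second order with coefficients $O(e^{-t})$, the operator $L$ is then equal to
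\[
L_0=-\partial_t^2+\partial_t+\mathcal A_t,\qquad \mathcal A_t=-(e^tE+J)^2+\nabla_{\mathcal H}^*\nabla_{\mathcal H}-2\mathring\cR_0 .
\]
Here $E$ is the generator of the circle action with $\sigma(E)=1$, and $J$ is the infinitesimal rotation of $\mathcal V$. The horizontal connection $\nabla_{\mathcal H}$ is pulled back from $S$, and $\cR_0$ is the curvature of $\HH^2\times S$. In case (C) we put $J=0$ and replace $-2\mathring\cR_0$ by $2$.

In cases (R) and (T) with $n=4$, let $\cK$ be the space of trace-free divergence-free symmetric $2$-tensors on $S$. This is the tangent space to Teichm\"uller space. In all other cases let $\cK=0$. Put $\delta_1=0.35$ in case (R) with $n\geq5$, and $\delta_1=1$ otherwise.

\begin{lemma}\label{lem:spectrum}
There is $t_0$ such that, for $t\geq t_0$, the self-adjoint operator $\mathcal A_t$ on $L^2(P)$ has kernel $\cK$ and is at least $\delta_1^2+\delta_1$ on $\cK^\perp$.
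\end{lemma}

\begin{proof}
The operator commutes with the circle action. On nonzero Fourier modes its first term is at least a positive multiple of $e^{2t}$, for large $t$. So we consider invariant sections. In case (C), $\mathcal A_t=\nabla_S^*\nabla_S+2$.

For tensors, decompose
\[
S^2(\mathcal V\oplus\mathcal H)=\R g_{\mathcal V}\oplus\R g_S\oplus S_0^2\mathcal V\oplus(\mathcal V\otimes\mathcal H)\oplus S^2_0\mathcal H .
\]
On the first two summands $J=0$ and $\mathring\cR_0=-1$. On the third, $-J^2=4$ and $\mathring\cR_0=1$. So $\mathcal A_t\geq2$ on all three. On the fourth, $\mathcal A_t=1+\nabla_S^*\nabla_S\geq2$, by the Bochner formula for $1$-forms on $S$.

On the last summand, $\mathcal A_t$ is the operator $L_S=\nabla^*\nabla-2\mathring\cR$ of $S$. For $n\geq5$, Koiso's inequality \eqref{eq:koiso} below, applied on $S$, gives $L_S\geq\frac{n-4}{n-3}\geq\frac12$. For $n=4$, $L_S$ vanishes on $\cK$. The orthogonal complement of $\cK$ consists of the trace-free symmetrized derivatives $\delta_0^*\eta$ of $1$-forms $\eta$. Since $L_S\delta_0^*\eta=\delta_0^*(dd^*+d^*d+2)\eta$, we have $L_S\geq2$ there.
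\end{proof}

\begin{lemma}\label{lem:cusp}
Let $0<\delta\neq\delta_1$. Suppose that $|h|_{2,\alpha}\leq Ae^{t/2}$ and $|L_0h|_{0,\alpha}\leq Ae^{-\delta t}$ for $t\geq t_0$. Then there is $k\in\cK$ with $|k|\leq CA$ and
\[
|h-k|_{2,\alpha}\leq CA\,e^{-\min(\delta,\delta_1)t}.
\]
\end{lemma}

\begin{proof}
The projection $k(t)$ of $h(t)$ to $\cK$ satisfies $|k''-k'|\leq CAe^{-\delta t}$. The growth bound excludes the solution $e^t$. So $|k'|\leq CAe^{-\delta t}$, and $k(t)$ converges at this rate to some $k$.

Let $\phi(t)$ be the $L^2(P)$ norm of $h(t)-k(t)$. By Lemma \ref{lem:spectrum},
\[
-\phi''+\phi'+(\delta_1^2+\delta_1)\phi\leq CAe^{-\delta t}
\]
in the weak sense. The homogeneous solutions are $e^{-\delta_1t}$ and $e^{(1+\delta_1)t}$, and $\phi$ grows more slowly than the second. So the maximum principle gives $\phi\leq CAe^{-\min(\delta,\delta_1)t}$.

The $L^2$ norm on a pulled back ball is bounded by a constant times the largest $L^2(P)$ norm on the slices it meets. Since $L_0k=0$, interior Schauder estimates finish the proof.
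\end{proof}

\subsection{Uniform invertibility}

\begin{lemma}\label{lem:coercive}
There is $c_1>0$ such that $\langle Lh,h\rangle_{L^2}\geq c_1\|h\|^2_{L^2}$ for all large $R$ and all compactly supported $h$.
\end{lemma}

\begin{proof}
Case (C) is clear. On an Einstein manifold with constant $-1$, the operator $L$ acts on multiples of the metric as $\nabla^*\nabla+2$. For trace-free $h$, Koiso's inequality \cite[12.67--12.71]{Bes} states that
\begin{equation}\label{eq:koiso}
\langle Lh,h\rangle_{L^2}\geq-(n-2)\int K_{\max}|h|^2,
\end{equation}
where $K_{\max}$ is the largest sectional curvature at each point. We use this in case (R).

In case (T) we use the chiral Weitzenb\"ock formula instead (compare \cite{BR}, \cite{FKS}, \cite{Art}). Identify trace-free symmetric tensors with $\Lambda^+\otimes\Lambda^-$. Then $\mathring\cR=1+\cR^++\cR^-$. Regard $h$ as a self-dual $2$-form with values in $\Lambda^-$. The curvature of $\Lambda^-$ is anti-self-dual, so it does not enter the Weitzenb\"ock formula, which reads $(d+d^*)^2=\nabla^*\nabla-2\cR^+-2$. Therefore
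\[
L=(d+d^*)^2-2\cR^-\geq2\kappa .
\]

For $g_R$ these formulas acquire terms bounded by $C|\Ric(g_R)+g_R|\,|h|^2$. Such terms are $o(1)|h|^2$ and are supported in the gluing shell. So in both cases
\begin{equation}\label{eq:interior}
\int_{N\setminus\{t>t_1\}}|h|^2\leq C(t_1)\,\langle Lh,h\rangle_{L^2}\qquad\text{for every }t_1 .
\end{equation}

Next, suppose that $h$ is supported in $\{t>t_1-1\}$. Hardy's inequality $\int|\partial_th|^2e^{-t}dt\geq\frac14\int|h|^2e^{-t}dt$ and Lemma \ref{lem:spectrum} give $L_0\geq\frac14$ on such $h$. The quadratic forms of $L$ and $L_0$ differ by $O(e^{-t_1})\|h\|_{H^1}^2$. Hence $L\geq\frac18$ on such $h$, if $t_1$ is large.

For general $h$, take cutoff functions with $\chi_1^2+\chi_2^2=1$, where $\chi_2=0$ off $\{t>t_1-1\}$ and $\chi_2=1$ on $\{t\geq t_1\}$. Then
\[
\sum_i\langle L\chi_ih,\chi_ih\rangle_{L^2}=\langle Lh,h\rangle_{L^2}+\sum_i\int|d\chi_i|^2|h|^2 .
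\]
By \eqref{eq:interior}, the left side is at least $\frac18\|\chi_2h\|_{L^2}^2$ and the right side is at most $C\langle Lh,h\rangle_{L^2}$. Adding \eqref{eq:interior} proves the lemma.
\end{proof}

Extend $t$ by $0$ outside the cusp. For $j=0,2$, let $\cY_j$ be the Banach space with norm
\[
\|h\|_j=\|h\|_{H^j}+\sup_Ne^{t/3}|h|_{j,\alpha}.
\]
Fix a cutoff function $\chi(t)$ which vanishes near $t=0$ and equals $1$ for $t\geq1$. For $k\in\cK$ put $\tilde k=\chi b^2k$, with $b$ as in (M1). Then $\tilde k\in H^2$ and $L\tilde k=O(e^{-t})$.

\begin{proposition}\label{prop:inverse}
For large $R$, the map $(k,h)\mapsto L(\tilde k+h)$ is an isomorphism $\cK\oplus\cY_2\to\cY_0$ whose inverse is uniformly bounded.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:coercive} and the curvature bounds, $L:H^2\to L^2$ is invertible with uniformly bounded inverse. This gives injectivity, since $\tilde k\in\cY_2$ only for $k=0$.

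Let $F\in\cY_0$ and $u=L^{-1}F$. A unit ball at height $t$ has volume at least $C^{-1}e^{-t}$. So Schauder estimates on pulled back balls give $|u|_{2,\alpha}\leq Ce^{t/2}\|F\|_0$ on all of $N$. In the cusp it follows that $|L_0u|_{0,\alpha}\leq C(e^{-t/3}+e^{-t/2})\|F\|_0$. Lemma \ref{lem:cusp} with $\delta=\frac13$ now provides $k\in\cK$ with $|k|+\|u-\tilde k\|_2\leq C\|F\|_0$.
\end{proof}

\section{Constructing the Einstein metric}\label{sec:proof}

\subsection{Existence in cases (R) and (T)}
We first vary the structure at the end of the cusp. This step is empty when $\cK=0$.

For small $k\in\cK$, let $g_{S,k}=g_S+k+O(|k|^2)$ be the hyperbolic metric conformal to $g_S+k$. It has the same area as $g_S$. So there are forms $\sigma_k=\sigma+O(|k|^2)$, smooth in $k$ and differing from $\sigma$ by forms on $S$, such that $d\sigma_k$ is the same multiple of the area form of $g_{S,k}$ for all $k$. Put
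\[
\lambda_k^\circ=dt^2+a^2\sigma_k^2+b^2g_{S,k},\qquad g_{R,k}=g_R+\chi(\lambda^\circ_k-\lambda^\circ).
\]
The metric $\lambda_k^\circ$ is locally isometric to $\lambda^\circ$, by maps which preserve $t$. In particular it is Einstein. The derivative of $g_{R,k}$ at $k=0$ is $\tilde k$.

Let $\cB=\delta+\frac12d\tr$ be the Bianchi operator. For $\hat g=g_{R,k}+h$, define
\[
\Phi(k,h)=\Ric(\hat g)+\hat g+\delta^*_{\hat g}\eta,\qquad \eta=\cB_{g_{R,k}}h+\cB_{g_R}\tilde k .
\]
The tensor $\tilde k$ is horizontal, trace-free and divergence-free for $\lambda^\circ$. Therefore, by (M1),
\begin{equation}\label{eq:tail}
\cB_{g_R}\tilde k=O(|k|e^{-2t}),\qquad \Phi(k,0)=O(|k|e^{-2t})\qquad\text{in the cusp.}
\end{equation}
It follows that $\Phi$ maps a ball of fixed radius in $\cK\oplus\cY_2$ to $\cY_0$. Its first two derivatives are uniformly bounded there, because $\|uv\|_0\leq C\|u\|_0\sup|v|_{0,\alpha}$.

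By (M2), $\|\Phi(0,0)\|_0=o(1)$. The linearization of the Ricci tensor is $\frac12\Delta_L-\delta^*\cB$, where $\Delta_L$ is the Lichnerowicz Laplacian. Hence
\[
D\Phi_{(0,0)}(k,h)=\tfrac12(\Delta_L+2)(\tilde k+h).
\]
This differs from $\frac12L(\tilde k+h)$ by an operator of norm $o(1)$. By Proposition \ref{prop:inverse} and the inverse function theorem, for large $R$ the map $\Phi$ has a zero with
\[
\e:=|k|+\|h\|_2=o(1).
\]

The equation $\Phi=0$ is elliptic in $h$. So $h$ is smooth and all of its derivatives are bounded. Applying $\cB_{\hat g}$ to the equation gives $(\nabla^*\nabla-\Ric(\hat g))\eta=0$. Since $\eta\in H^1$ and $\Ric(\hat g)<0$, we conclude that $\eta=0$. Thus $\Ric(\hat g)=-\hat g$. The metric $\hat g$ is $A$-regular. It is uniformly close to $g_R$, so it is complete and has finite volume.

\subsection{Existence in case (C)}
Here we solve
\[
\log\frac{(\omega_R+i\partial\bar\partial h)^m}{m!\,\Omega}-h=0
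\]
for a function $h\in\cY_2$. At $h=0$ the left side is supported in the gluing shell, has norm $o(1)$, and has derivative $-\frac12L$. As before, we obtain a smooth solution with $\e=\|h\|_2=o(1)$, and each derivative of $h$ is uniformly $o(1)$. The metric $\hat g$ with K\"ahler form $\omega_R+i\partial\bar\partial h$ is Einstein, $A$-regular, complete and of finite volume.

\subsection{The sign of the curvature}
Assume that $n=4$ or that we are in case (C), so that $\delta_1=1$. The negative curvature in (M3) is only of size $e^{-t}$, and so we must improve the estimate $|h|_{2,\alpha}\leq\e e^{-t/3}$. For large $t$, the equation and \eqref{eq:tail} give
\[
|L_0h|_{0,\alpha}\leq C\big(\e e^{-2t}+e^{-t}|h|_{2,\alpha}+|h|_{2,\alpha}^2\big).
\]
Here $L_0$ is formed with $g_{S,k}$ and $\sigma_k$ when $\cK\neq0$. The constants in Lemma \ref{lem:cusp} are uniform for small $k$.

Apply Lemma \ref{lem:cusp}, first with $\delta=\frac23$ and then with $\delta=\frac43$. The limit term vanishes each time, because $h\to0$. We obtain
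\[
|h|_{2,\alpha}\leq C\e e^{-t}.
\]
In case (C), Schauder estimates give the same bound for $|h|_{4,\alpha}$.

Thus in the cusp, $\hat g$ is within $C(\e e^{-t}+e^{-2t})$ in $C^2$ of a metric locally isometric to $\lambda^\circ$. By (M3), there is a fixed $t_1$ such that $\hat g$ has negative sectional curvature on $\{t>t_1\}$ when $R$ is large. In case (T) its curvature operator is negative definite there.

On the rest of $N$, the function $\kappa$ of $g_R$ is bounded below, and $\hat g-g_R=o(1)$ in $C^2$. So $\kappa>0$ for $\hat g$. Finally, in case (T), Theorem \ref{thm:model}(3) shows that the sectional curvature of $g_R$ is bounded above by a negative constant beyond some fixed value of $w$. The same then holds for $\hat g$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:orbifold}}
Form $g_R$ from the metric of Theorem \ref{thm:model} with $\beta=1/d$. This is a smooth metric on a closed orbifold. It satisfies (M2), and its function $\kappa$ has a uniform positive lower bound. So the chiral formula in the proof of Lemma \ref{lem:coercive} gives $L\geq c_1>0$ directly.

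Proposition \ref{prop:inverse} and the existence argument above now apply in orbifold charts, with $t=0$ and $\cK=0$. They produce an Einstein metric which is $o(1)$-close to $g_R$ in $C^2$. In particular its operator $\cR^-$ is negative definite. \qed

\end{document}
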